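\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Proof}{{\it Proof. }}
\newcommand{\QED}{{\hfill $Q.E.D.$}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\sgn}{{\rm sgn}}

\begin{document}

\title[Locally symmetric rational homology spheres]
{Locally symmetric rational homology spheres in every possible dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a rational homology sphere be the quotient of a symmetric space of
non-compact type by a lattice. If the lattice lies in the identity component
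of the isometry group then, by a theorem of Johnson, the symmetric space is
a real hyperbolic space or ${\rm SL}_3(\R)/{\rm SO}(3)$.

We make no assumption on the lattice and determine the dimensions in which
such rational homology spheres exist: they are exactly the $n\ge 3$ with
$n\not\equiv 2$ mod $4$. We also decide which products of hyperbolic planes,
hyperbolic $3$-spaces and lines occur as universal coverings, and we give
irreducible arithmetic examples in dimensions $4$ and $8$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{jo} F. E. A. Johnson took up the question of which spheres have the
homology of a closed aspherical manifold, and examined it for locally
symmetric spaces. The problem of finding locally symmetric homology spheres
is discussed again by Emery in \cite[1.3]{em}. We use the following
terminology.

\begin{df}
Let $R$ be a subring of $\Q$. A closed $n$-manifold $M$ is

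1) an $R$-homology sphere if $H^*(M;R)\cong H^*(S^n;R)$, and $R$-acyclic if
it has the $R$-cohomology of a point,

2) modelled on $X$, a symmetric space of non-positive curvature, if
$M=\Gamma\backslash X$ for a torsion free cocompact lattice
$\Gamma\subset{\rm Isom}(X)$,

3) locally symmetric of non-compact type if it is modelled on such an $X$
with no Euclidean factor.
\end{df}

Hyperbolic rational homology $3$-spheres are abundant, and Szczepa\'nski
\cite{szc} found flat rational homology spheres in all odd dimensions.
In dimension $4$, aspherical rational homology spheres were constructed by
Luo \cite{luo}, and aspherical integral homology spheres by Ratcliffe and
Tschantz \cite{rt}.

For spaces of non-compact type in higher dimension the known results are
negative. Johnson proved (\cite[Theorem 7]{jo}, see also
\cite[Corollary 4]{em}) that if $\Gamma\backslash X$ is a rational homology
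$n$-sphere and $\Gamma$ lies in the identity component of ${\rm Isom}(X)$,
then $X$ is the hyperbolic space $\HH^n$ or ${\rm SL}_3(\R)/{\rm SO}(3)$.
Emery \cite{em} proved that there is no arithmetic hyperbolic example of even
dimension $n>4$. To our knowledge the literature contains no example of
non-compact type in any dimension $n\ge 5$.

When $X$ is a product, however, orientability of $\Gamma\backslash X$ does
not force $\Gamma$ into the identity component: an isometry may reverse the
orientation of an even number of factors. Such isometries remove the volume
forms of the factors from the cohomology. The difficulty is to make them act
freely and to remove all the other classes at the same time. In even
dimension there is little room, because the equation $\chi=2$ fixes the
volume. We shall treat the following problems.

\bigskip
\centerline{\it 1. The dimension problem}

\begin{teo}\label{dim}
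There is a rational homology $n$-sphere which is locally symmetric of
non-compact type if and only if $n\ge 3$ and $n\not\equiv 2$ mod $4$.
For every odd $n\ge 5$ there are infinitely many homotopy types of them.
\end{teo}

\medskip
\centerline{\it 2. Which symmetric spaces occur?}

If all irreducible factors have dimension at most $3$ we have a complete
answer.

\begin{teo}\label{products}
Let $X=(\HH^2)^a\times(\HH^3)^b\times\R^c$ have positive dimension. There is
a rational homology sphere modelled on $X$ if and only if

(i) $b=c=0$ and $a$ is even, or

(ii) $b+c$ is odd.

It can be chosen to be a $\Z[1/6]$-homology sphere in case (i), and a
$\Z[1/2]$-homology sphere in case (ii). In case (ii) with $a\ge 1$ there are
infinitely many homotopy types.
\end{teo}

In even dimension Johnson's theorem has the following substitute, valid for
every lattice.

\begin{teo}\label{restr}
If a rational homology sphere of even dimension $n$ is modelled on $X$, then
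$4$ divides $n$ and $X$ is a product of real hyperbolic spaces of even
dimension.
\end{teo}

\medskip
\centerline{\it 3. Can the lattice be irreducible?}

The manifolds which we construct for Theorem \ref{products} are finitely
covered by products of circles, surfaces and $3$-manifolds. This is not
forced, and Emery's theorem does not extend to higher rank.

\begin{teo}\label{irr}
There are irreducible arithmetic lattices in ${\rm PGL}_2(\R)^2$ and in
${\rm PGL}_2(\R)^4$ whose quotients are rational homology spheres, of
dimension $4$ and $8$ respectively.
\end{teo}

\medskip
\centerline{\it 4. Acyclic manifolds}

\begin{teo}\label{acyc}
For every $k\ge 1$ there is a closed $\Z[1/6]$-acyclic manifold modelled on
$(\HH^2)^{2k}$. In particular, every continuous map of this manifold to
itself has a fixed point.
\end{teo}

Our constructions rest on several known ones. In even dimension we start from
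varieties with the Betti numbers of a product of projective lines: a surface
from the list of Bauer and Catanese \cite{bc}, a surface of the kind studied
by Shavel \cite{sh}, and a fourfold of D\v{z}ambi\'c \cite{dz}. Antiholomorphic
involutions of such surfaces are studied in \cite{bfgk} and \cite{sza}. One
free antiholomorphic involution suffices in dimension $4$. To reach all
dimensions $4k$ we need a free action which reverses each factor separately.
In odd dimension we combine groups of the type used for flat
Hantzsche--Wendt manifolds (\cite{szc}, \cite{mr}) with colourings of
right-angled polytopes (\cite{dj}, \cite{fkr}).

The existence of real hyperbolic rational homology spheres of dimension
$n\ge 4$ is not decided here.

\section{Parallel forms and group actions}

\subsection{Free quotients}

Let a finite group $G$ act on $Y_1$ and $Y_2$. The diagonal action on
$Y_1\times Y_2$ is free exactly when
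$$ (*)\quad \hbox{no element $g\ne 1$ has a fixed point both on $Y_1$ and on
$Y_2$.} $$
This is the principle behind Beauville's surface (\cite[p.~159]{be}; see
\cite{bcg} for its group theoretic form). We compute the cohomology of free
quotients by means of two lemmas.

\begin{lem}\label{transfer}
Let a finite group $G$ act freely on a closed manifold $Y$, and let
$R\subset\Q$ be a ring in which $|G|$ is invertible. Then
$H^*(Y/G;R)=H^*(Y;R)^G$. If $H^*(Y;R)$ is a free $R$-module, then
$H^*(Y/G;R)$ is free, with ranks the Betti numbers of $Y/G$.
\end{lem}

\Proof The first statement follows from the transfer. The second holds
because $R$ is a principal ideal domain. \QED

\medskip
An element of ${\rm Isom}(\HH^2)^d={\rm PGL}_2(\R)^d$ has a {\it sign vector}
in $\{\pm1\}^d$, which records the factors whose orientation it reverses. We
call a sign vector {\it even} if the product of its entries is $1$.

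\begin{lem}\label{signs}
Let $\Gamma\subset{\rm PGL}_2(\R)^d$ be a torsion free cocompact lattice and
$\Gamma^0:=\Gamma\cap{\rm PSL}_2(\R)^d$. Assume that
$\Gamma^0\backslash(\HH^2)^d$ has the Betti numbers of $(S^2)^d$. Let $E$ be
the group of sign vectors of $\Gamma$.

1. If $E=\{\pm1\}^d$, then $\Gamma\backslash(\HH^2)^d$ is $\Q$-acyclic.

2. If $E$ is the group of all even vectors, then $\Gamma\backslash(\HH^2)^d$
is a rational homology sphere.
\end{lem}

\Proof For $J\subset\{1,\dots,d\}$ let $\omega_J$ be the product of the area
forms of the factors indexed by $J$. These $2^d$ forms are parallel, hence
harmonic, and by the assumption they are a basis of
$H^*(\Gamma^0\backslash(\HH^2)^d;\R)$. An element with sign vector
$\epsilon$ multiplies $\omega_J$ by $\prod_{j\in J}\epsilon_j$. In the first
case only $J=\emptyset$ gives an invariant. In the second case only
$J=\emptyset$ and $J=\{1,\dots,d\}$ do. \QED

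\subsection{Restrictions in even dimension}

We begin with a computation of characteristic forms. Let $Y$ be an
irreducible symmetric space of non-compact type whose compact dual $U/K$ has
${\rm rank}\,U={\rm rank}\,K$. We take $U$ simply connected and $K$
connected. Let $\mathfrak t\subset\mathfrak k\subset\mathfrak u$ be a common
Cartan subalgebra. By Borel's theorem \cite{bo}, the Chern--Weil map
identifies the algebra of parallel forms on $Y$ with
$$ H^*(U/K;\R)=\R[\mathfrak t]^{W_K}/I, $$
where $I$ is generated by the $W_U$-invariants of positive degree. A
polynomial of degree $j$ gives a form of degree $2j$. Put
$$ s_j:=\sum_{\alpha\ {\rm root\ of}\ K}\alpha^j . $$
Up to a constant, the form of $s_j$ is the trace of the $j$-th power of the
curvature acting on the holonomy algebra. It is therefore preserved by all
isometries, and does not change when the metric is rescaled.

\begin{lem}\label{char}
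If $Y$ is not a real hyperbolic space, then either $s_2\notin I$, or
$\dim Y\ge 16$ and $s_4\notin I$.
\end{lem}

\Proof Suppose that $s_2\in I$. The part of degree $2$ of $I$ is spanned by
the Killing form of $\mathfrak u$. Hence the Killing form of $\mathfrak k$ is
a constant multiple of the restriction of that of $\mathfrak u$. If
$\mathfrak k$ has nonzero centre, the constant is $0$, so $\mathfrak k$ is
abelian and $Y=\HH^2$. Thus $\mathfrak k$ is semisimple.

On a simple ideal $\mathfrak k'$ the ratio of the two Killing forms is
$h(\mathfrak k')/(\iota\, h(\mathfrak u))$, where $h$ is the dual Coxeter
number and $\iota$ the Dynkin index. We go through Cartan's list
\cite[Chapter X]{he}. The ratio is $(p-2)/(p+q-2)$ for
$\mathfrak{so}(p)\subset\mathfrak{so}(p+q)$, and it is $(p+1)/(p+q+1)$ for
$\mathfrak{sp}(p)\subset\mathfrak{sp}(p+q)$. In the five exceptional cases
where $\mathfrak k$ is not simple, belonging to $G_2,F_4,E_6,E_7,E_8$, the
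number $h(\mathfrak k')/\iota$ is $2$ on one ideal and respectively
$2/3,4,6,10,18$ on the other. So, apart from the spheres, we are left with
the pairs
$$ (\mathfrak{so}(4m),\mathfrak{so}(2m)^2),\quad
(\mathfrak{sp}(2m),\mathfrak{sp}(m)^2)\qquad(m\ge2), $$
$$ (\mathfrak f_4,\mathfrak{so}(9)),\quad
(\mathfrak e_7,\mathfrak{su}(8)),\quad
(\mathfrak e_8,\mathfrak{so}(16)). $$
For all of them $\dim Y\ge16$.

Let $x_j$ be the $j$-th power sum of the weights of the standard
representation, of dimension $N$, of a classical Lie algebra. The sum of the
fourth powers of its roots is
$$ (N-8)x_4+3x_2^2,\qquad (N+8)x_4+3x_2^2,\qquad 2Nx_4+6x_2^2 $$
in the orthogonal, symplectic and unitary case respectively.

In the three exceptional cases $\mathfrak k$ is simple and $W_U$ has no
fundamental invariant of degree $3$ or $4$. The part of degree $4$ of $I$ is
then $\R x_2^2$. It does not contain $s_4$, in which $x_4$ has a nonzero
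coefficient.

In the two classical cases let $\zeta$ be a primitive cube root of unity.
Consider the point of $\mathfrak t\otimes\C$ where the weights take the
values $\pm1,0,\dots,0$ on the first factor of $\mathfrak k$ and
$\pm\zeta,\pm\zeta^2,0,\dots,0$ on the second. There $x_2=x_4=2$ on the first
factor and $x_2=x_4=-2$ on the second. In the orthogonal case the Pfaffian
vanishes, since $m\ge2$. So all $W_U$-invariants of degree between $1$ and
$4$ vanish at this point, while $s_4=24$. \QED

\medskip
{\it Proof of Theorem \ref{restr}.}
Let $M=\Gamma\backslash X$ be the rational homology sphere, so that
$\chi(M)=2$. By the Gauss--Bonnet formula (see \cite[Proposition 23]{se}),
$\chi(M)\ne0$ implies that $X$ has no Euclidean factor, that all its
irreducible factors satisfy the above condition on the ranks, and that
$\chi(M)$ has sign $(-1)^{n/2}$. In particular $4$ divides $n$.

Let $Y$ be an irreducible factor, and suppose $s_j\notin I$ for some $j>0$.
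Sum the corresponding forms over all factors of $X$ homothetic to $Y$. The
result is a nonzero parallel $2j$-form which descends to $M$. Hence $2j=n$,
and $X=Y$.

If $Y$ is not real hyperbolic, Lemma \ref{char} leaves two possibilities.
The second one gives $8=n\ge16$. The first one gives $n=4$, and then $X$ is
the complex hyperbolic plane. In that case $\chi(M)$ is three times the
absolute value of the signature, so it is not $2$. \QED

\section{The even case}

\subsection{A product of curves with two free involutions}

Let
$$ \Delta:=\langle x,y,c\ |\ x^3=y^3=c^2xy=1\rangle $$
be the orbifold fundamental group of the real projective plane with two cone
points of order $3$. This orbifold has Euler characteristic $-1/3$, so we may
regard $\Delta$ as a cocompact lattice in ${\rm PGL}_2(\R)$. Its orientation
character $w$ is given by $w(x)=w(y)=1$, $w(c)=-1$. Its elements of finite
order are the conjugates of the powers of $x$ and $y$.

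Let $G:=(\Z/3\Z)^2$, with basis $e_1,e_2$. Define surjections
$\varphi_1,\varphi_2:\Delta\to G$ by
\begin{equation}\label{phi}
\varphi_1(x)=e_1,\quad \varphi_1(y)=e_2,\qquad
\varphi_2(x)=e_1+e_2,\quad \varphi_2(y)=e_1-e_2,
\end{equation}
and $\varphi_i(c)=\varphi_i(x)+\varphi_i(y)$. The relations are respected
because $G$ has exponent $3$. Set
$$ \Pi:=\{(\gamma_1,\gamma_2)\in\Delta\times\Delta\ |\
\varphi_1(\gamma_1)=\varphi_2(\gamma_2)\},\qquad
\Pi^0:=\Pi\cap{\rm PSL}_2(\R)^2 . $$

\begin{prop}\label{four}
The lattice $\Pi$ is torsion free and has all four sign vectors. The surface
$S:=\Pi^0\backslash(\HH^2)^2$ has the Betti numbers of $S^2\times S^2$.
\end{prop}

\Proof The four vectors in (\ref{phi}) generate four different subgroups of
order $3$ of $G$. If $(\gamma_1,\gamma_2)\in\Pi$ has finite order, the common
value $\varphi_1(\gamma_1)=\varphi_2(\gamma_2)$ lies in one of the first two
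of these subgroups and in one of the last two. It is therefore $0$, and then
$\gamma_1=\gamma_2=1$. The elements $(c^3,1)$ and $(1,c^3)$ lie in $\Pi$, and
their sign vectors generate $\{\pm1\}^2$.

Let $C_i$ be the quotient of $\HH^2$ by $\ker\varphi_i\cap\ker w$, a torsion
free subgroup of index $18$ in $\Delta$. It is a compact Riemann surface with
$\chi(C_i)=-6$. The group $G$ acts on it, and $C_i/G$ is the orientation
double covering of the projective plane, that is, a sphere. We have
$$ S=(C_1\times C_2)/G, $$
and we have just checked condition $(*)$. Hence $\chi(S)=36/9=4$. Moreover
$H^1(S;\Q)=H^1(C_1;\Q)^G\oplus H^1(C_2;\Q)^G=0$. By Poincar\'e duality
$b_3(S)=0$, and so $b_2(S)=2$. \QED

\medskip
The surface $S$ belongs to the family with group $(\Z/3\Z)^2$ in \cite{bc}.
The group $\Pi/\Pi^0$ acts on it by lifts of the antipodal maps of the two
spheres $C_i/G$.

\begin{prop}\label{even}
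For every $k\ge1$ the manifold $P_k:=\Pi^k\backslash(\HH^2)^{2k}$ is
$\Z[1/6]$-acyclic, and its orientation double covering is a
$\Z[1/6]$-homology sphere.
\end{prop}

\Proof The product of $k$ copies of $S$ has the Betti numbers of
$(S^2)^{2k}$, and the lattice $\Pi^k$ has all sign vectors. The orientation
double covering of $P_k$ corresponds to the subgroup of elements with even
sign vector. So both statements hold over $\Q$ by Lemma \ref{signs}. The two
manifolds are free quotients of $(C_1\times C_2)^k$ by groups of order $36^k$
and $36^k/2$, and we conclude by Lemma \ref{transfer}. \QED

\medskip
{\it Proof of Theorem \ref{acyc}.}
Take $P_k$. Every self-map of it has Lefschetz number $1$. \QED

\subsection{Irreducible lattices}

We use two totally real fields $F$, of degree $d=2$ and $d=4$. Each has a
single prime $\pp$ over $2$ and a single prime $\qq$ over $5$. Their
invariants are as follows (see \cite[Table 2]{em} and \cite[Section 4]{dz}).
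$$
\begin{array}{c|c|c|c|c}
F & d & \zeta_F(-1) & N\pp & N\qq\\ \hline
\Q(\sqrt2) & 2 & 1/12 & 2 & 25\\
\Q(\theta),\ \theta=2\cos(\pi/10) & 4 & 2/3 & 4 & 5
\end{array}
$$
Let $\oo$ be the ring of integers of $F$. Let $B$ be the quaternion algebra
over $F$ ramified exactly at $\pp$ and $\qq$, and let $\OO\subset B$ be a
maximal order. The real places embed $B^*/F^*$ in ${\rm PGL}_2(\R)^d$. The
sign vector of $x\in B^*$ is the vector of signs of the conjugates of its
reduced norm $\Nrd(x)$. The group
$\Gamma^1:=\{x\in\OO\ |\ \Nrd(x)=1\}/\pm1$ is an irreducible cocompact
arithmetic lattice. We need three classical facts.

\begin{itemize}
\item[A)] Its Euler characteristic is $2\zeta_F(-1)(N\pp-1)(N\qq-1)$
(see \cite[Section 2]{dz}). In both our cases this number is $2^d$.
\item[B)] The quotient of $(\HH^2)^d$ by a torsion free irreducible cocompact
lattice in ${\rm PSL}_2(\R)^d$ has the same $j$-th Betti number as $(S^2)^d$
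for all $j\ne d$ (Matsushima and Shimura \cite{ms}).
\item[C)] Since $B$ is split at all real places, $\Nrd(\OO^*)=\oo^*$
(Eichler; see \cite[Chapter III]{vi}).
\end{itemize}

For $d=4$ the quotient by $\Gamma^1$ is one of D\v{z}ambi\'c's fourfolds. We
enlarge the lattice by setting
$$ V:=\{u\in\oo^*\ |\ u \hbox{ is a square modulo }\qq\},\qquad
\Gamma:=\{x\in\OO^*\ |\ \Nrd(x)\in V\}/\oo^* . $$
By C) the reduced norm gives an isomorphism
$\Gamma/\Gamma^1\cong V/\oo^{*2}$.

\begin{lem}\label{tf}
The group $\Gamma$ is torsion free.
\end{lem}

\Proof The algebras $B\otimes F_\pp$ and $B\otimes F_\qq$ have no zero
divisors. So a quadratic extension of $F$ contained in $B$ splits neither at
$\pp$ nor at $\qq$. Let $x\in\OO^*$ represent an element of $\Gamma$ of prime
order $\ell$.

If $\ell=2$, then $x$ has trace $0$ and $x^2=-\Nrd(x)$. Both $-1$ and
$\Nrd(x)$ are squares in $F_\qq$ by Hensel's lemma. Thus $F(x)$ splits at
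$\qq$, a contradiction.

If $\ell$ is odd, the element lies in $\Gamma^1$, and we may take for $x$ a
primitive $\ell$-th root of unity. Then $x+x^{-1}\in F$, so either $\ell=3$,
or $\ell=5$ and $d=4$. For $\ell=3$ the extension $F(x)$ splits at the prime
with residue field $\F_{25}$ if $d=2$, and at the prime with residue field
$\F_4$ if $d=4$. For $\ell=5$ the field $F(x)$ is the field of $20$-th roots
of unity. This equals $F(\sqrt{-1})$, which splits at $\qq$. \QED

\begin{lem}\label{units}
The sign map identifies $V/\oo^{*2}$ with $\{\pm1\}^2$ if $d=2$, and with the
group of even vectors in $\{\pm1\}^4$ if $d=4$.
\end{lem}

\Proof By Dirichlet's theorem $\oo^*/\oo^{*2}$ has order $2^d$.

Let $d=2$. An element of $\F_{25}^*$ is a square if and only if its norm is a
square in $\F_5$. Every unit has norm $\pm1$, so $V=\oo^*$. The signs of $-1$
and $1+\sqrt2$ generate $\{\pm1\}^2$.

Let $d=4$. The minimal polynomial of $\theta$ is $f(t)=t^4-5t^2+5$, and
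$\qq=(\theta)$. We order the conjugates of $\theta$ as
$$ 1.902\ldots,\quad -1.902\ldots,\quad 1.175\ldots,\quad -1.175\ldots $$
Since $f(-1)=f(2)=1$, the numbers $1+\theta$ and $2-\theta$ are units. So is
$\theta^2-2=(1+\sqrt5)/2$. Modulo $\qq$ we have $2-\theta\equiv2$, which is
not a square. Hence $V/\oo^{*2}$ has order $8$. The units
$$ -1,\qquad 1+\theta,\qquad (2-\theta)(\theta^2-2) $$
are congruent to $-1,1,1$, so they lie in $V$. Their signs are
$$ (-,-,-,-),\qquad (+,-,+,-),\qquad (+,+,-,-). $$
These generate the group of even vectors, which has order $8$. \QED

\medskip
{\it Proof of Theorem \ref{irr}.}
By Lemma \ref{units} we have $\Gamma\cap{\rm PSL}_2(\R)^d=\Gamma^1$. By Lemma
\ref{tf} and facts A) and B), the quotient $\Gamma^1\backslash(\HH^2)^d$ is a
manifold with the Betti numbers of $(S^2)^d$. We apply Lemma \ref{signs}.
For $d=4$ it shows that $\Gamma\backslash(\HH^2)^4$ is a rational homology
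$8$-sphere. For $d=2$ it shows that $\Gamma\backslash(\HH^2)^2$ is
$\Q$-acyclic, and that its orientation double covering is a rational homology
$4$-sphere. \QED

\section{The odd case}

Throughout this section $R:=\Z[1/2]$. Let
$D:=\langle\rho,\tau\rangle\cong(\Z/2\Z)^2$, and let $\sgn$ be the character
of $D$ with $\sgn(\rho)=-1$ and $\sgn(\tau)=1$.

\begin{df}
A block is a Riemannian $R$-homology sphere with an isometric action of $D$
such that

(i) the orientation character of the action is $\sgn$,

(ii) $\tau$ has no fixed point.
\end{df}

The unit circle in $\C$ is a block, with $\rho(z)=\bar z$ and $\tau(z)=-z$.
We shall construct a hyperbolic block of dimension $3$, and hyperbolic
surfaces each of which can take the place of two blocks.

\subsection{Right-angled polytopes}

We recall a construction from \cite{dj}. Let $Q\subset\HH^d$ be a compact
right-angled polytope and $A$ an elementary abelian $2$-group. Attach to each
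facet a label in $A$, in such a way that the labels generate $A$ and the $d$
labels at each vertex are independent. This defines a surjection of the
reflection group of $Q$ onto $A$ with torsion free kernel. The quotient $Y$
of $\HH^d$ by the kernel is a closed hyperbolic manifold, on which $A$ acts
with quotient $Q$. A point lying over the interior of a face $f$ has as
stabiliser the subgroup $A_f$ generated by the labels of the facets
containing $f$.

For a character $\psi:A\to\{\pm1\}$ let $Q_\psi$ be the union of the facets
on whose labels $\psi$ has the value $-1$. The next formula is well known
(see \cite{cp}).

\begin{lem}\label{col}
The $\psi$-eigenspace of $H^*(Y;R)$ is isomorphic to $H^*(Q,Q_\psi;R)$.
In particular it is $R$ in degree $0$ if $Q_\psi$ is empty, it is $R$ in
degree $d$ if $Q_\psi=\partial Q$, and it vanishes if $Q_\psi$ is a disc.
\end{lem}

\Proof The cells of $Y$ over a face $f$ are indexed by $A/A_f$. They
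contribute one generator to the $\psi$-eigenspace of the cellular cochain
complex if $\psi$ is trivial on $A_f$, that is, if $f\not\subset Q_\psi$.
Otherwise they contribute nothing. This eigenspace is therefore the cellular
cochain complex of $(Q,Q_\psi)$. \QED

\subsection{The factors}

Ferrari, Kolpakov and Reid \cite{fkr} obtained rational homology spheres with
a free involution from labellings of the dodecahedron. We give a labelling
for which all that we need can be checked by hand.

\begin{prop}\label{block}
There is a block which is a hyperbolic $3$-manifold.
\end{prop}

\Proof Let $Q$ be the right-angled dodecahedron. Call its facets $T$ (top),
$B$ (bottom) and $U_i,L_i$ for $i\in\Z/5\Z$. The adjacent pairs are
$$ TU_i,\quad U_iU_{i+1},\quad U_iL_i,\quad U_{i+1}L_i,\quad
L_iL_{i+1},\quad L_iB . $$
We define three sets $W_1,W_2,W_3$ of facets, and list them together with
their sums modulo $2$.
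$$
\begin{array}{l|l}
W_1 & L_1,\ U_2,\ T,\ U_0,\ L_4,\ L_3\\
W_2 & U_3,\ T,\ U_1,\ L_1,\ B,\ L_4\\
W_3 & T,\ U_1,\ U_2\\
W_1+W_2 & U_0,\ U_1,\ U_2,\ U_3,\ L_3,\ B\\
W_1+W_3 & L_1,\ U_1,\ U_0,\ L_4,\ L_3\\
W_2+W_3 & U_3,\ U_2,\ L_1,\ B,\ L_4\\
W_1+W_2+W_3 & U_0,\ T,\ U_3,\ L_3,\ B
\end{array}
$$
The set $W_3$ consists of the three facets at a vertex. In each of the other
rows two facets meet if and only if they are consecutive in the row. So the
union of the facets in any row is a disc, and so is the union of the
remaining facets.

Let $A:=\F_2^4$. Give a facet the label $(1,w_1,w_2,w_3)$, where $w_i=1$ if
the facet lies in $W_i$ and $w_i=0$ otherwise. The four values of $(w_1,w_2)$
are taken on the sets
$$ \{T,L_1,L_4\},\quad \{U_0,U_2,L_3\},\quad \{U_1,U_3,B\},\quad
\{U_4,L_0,L_2\}. $$
None of these contains two adjacent facets. Thus at each vertex the three
vectors $(1,w_1,w_2)$ are distinct, hence linearly independent. It follows
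that the labels at a vertex are independent, and that their span does not
contain $\tau:=(0,0,0,1)$.

The set $Q_\psi$ is empty for the trivial character, and it is $\partial Q$
for the character given by the first coordinate. For the other $14$
characters it is one of the discs found above. In particular the labels
generate $A$. By Lemma \ref{col} the manifold $Y$ is an $R$-homology sphere,
and the orientation character of $A$ is given by the first coordinate. The
element $\tau$ preserves the orientation and has no fixed point. We take for
$\rho$ any label. \QED

\begin{prop}\label{surf}
For every $k\ge2$ there is a closed orientable hyperbolic surface $\Sigma$,
with $\chi(\Sigma)=8(1-k)$, and an isometric action of $D\times D$ on it such
that

1. the orientation character is $(d_1,d_2)\mapsto\sgn(d_1)\sgn(d_2)$,

2. $(d_1,d_2)$ has no fixed point if $d_1=\tau$ or $d_2=\tau$,

3. $(\rho\tau,\rho)$ fixes no nonzero element of $H^1(\Sigma;R)$.
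\end{prop}

\Proof Let $Q$ be a right-angled polygon with $2k+2$ sides and let
$A:=D\times D$. Put
$$ \alpha:=(\rho\tau,1),\quad \beta:=(1,\rho),\quad
\alpha':=(\rho,1),\quad \beta':=(1,\rho\tau), $$
and label the sides in cyclic order by
$$ \underbrace{\alpha,\beta,\ \dots,\ \alpha,\beta}_{2k},\ \alpha',\ \beta' . $$
The resulting surface has Euler characteristic $16(1-(2k+2)/4)=8(1-k)$. The
character in 1 has the value $-1$ on every label, so it is the orientation
character. Every stabiliser lies in a subgroup generated by one of
$\alpha,\alpha'$ and one of $\beta,\beta'$. No element of such a subgroup has
a coordinate equal to $\tau$, which proves 2.

Let $\psi$ be a character which is trivial on $\alpha\beta=(\rho\tau,\rho)$.
The boundary of $Q$ is divided into three arcs, namely the first $2k$ sides
taken together and the two remaining sides. The set $Q_\psi$ is a union of
some of these arcs. So it is empty, an arc, or all of $\partial Q$. By Lemma
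\ref{col} the character $\psi$ does not occur in $H^1(\Sigma;R)$. \QED

\subsection{The quotient}

Let $m\ge3$ be odd. For $i\in\Z/m\Z$ let $g_i\in D^m$ be the element with
$\tau$ in position $i$, with $\rho\tau$ in position $i+1$, and with $\rho$ in
all other positions. Let $G_m\subset D^m$ be the subgroup generated by the
$g_i$.

\begin{lem}\label{free}
Every element $g\ne1$ of $G_m$ has a coordinate equal to $\tau$.
\end{lem}

\Proof For $J\subset\Z/m\Z$ put $g_J:=\prod_{i\in J}g_i$. Let $\delta_j$ be
$1$ if $j\in J$ and $0$ otherwise. The $j$-th coordinate of $g_J$ is
$$ \rho^{\,|J|-\delta_j}\ \tau^{\,\delta_j+\delta_{j-1}} . $$
As $m$ is odd, the product of all the $g_i$ is $1$. Passing to the complement
if necessary, we can write $g=g_J$ with $|J|$ odd, and $J$ is a proper subset
because $g\ne1$. Choose $j\in J$ with $j-1\notin J$. Then the $j$-th
coordinate of $g$ is $\tau$. \QED

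\medskip
Let now $0\le 2a<m$. Let $\Sigma_1,\dots,\Sigma_a$ be surfaces as in
Proposition \ref{surf}, and let $Y_{2a+1},\dots,Y_m$ be blocks. The group
$D^m$ acts on
$$ Y:=\Sigma_1\times\dots\times\Sigma_a\times Y_{2a+1}\times\dots\times Y_m , $$
on $\Sigma_j$ through the coordinates $2j-1$ and $2j$, and on $Y_i$ through
the coordinate $i$.

\begin{prop}\label{odd}
The group $G_m$ acts freely on $Y$, and $Y/G_m$ is an $R$-homology sphere.
\end{prop}

\Proof An element of $D^m$ with a coordinate equal to $\tau$ has no fixed
point on the corresponding factor. So the action is free by Lemma \ref{free}.
By Lemma \ref{transfer} it remains to find the invariants in $H^*(Y;R)$.

The cohomology of each factor is free over $R$, so $H^*(Y;R)$ is the tensor
product of these modules. For $0\le j\le a$ let $V_j$ be the submodule
obtained by keeping the whole cohomology of $\Sigma_1,\dots,\Sigma_j$, and
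only the degree $0$ and the top degree of every other factor. Then
$V_a=H^*(Y;R)$.

For $1\le j\le a$ consider $h_j:=g_{2j-1}g_{2j}$. Its coordinates in the
positions $2j-1,2j,2j+1$ are $\rho\tau,\rho,\tau$, and its other coordinates
are trivial. Thus $h_j$ is the identity on $\Sigma_1,\dots,\Sigma_{j-1}$, it
acts as $(\rho\tau,\rho)$ on $\Sigma_j$, and it preserves the orientation of
every factor. By property 3 of Proposition \ref{surf}, its invariants in
$V_j$ are exactly $V_{j-1}$. By descending induction all invariants of $G_m$
lie in $V_0$.

A basis of $V_0$ is given by the products of the top classes of a set of
factors. Let $J\subset\Z/m\Z$ be the set of positions belonging to these
factors. Then $g_i$ multiplies the product by $(-1)^{|J\setminus\{i\}|}$. If
$J$ is a nonempty proper subset, this sign takes different values for $i\in J$
and for $i\notin J$, so it is not always $1$. If $J$ is empty or everything,
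it is always $1$, since $m$ is odd. Hence the invariants are spanned by $1$
and the top class of $Y$. \QED

\medskip
{\it Proof of Theorem \ref{products}.}
If $b+c$ is even, then $X$ has even dimension. By Theorem \ref{restr} a
rational homology sphere can then exist only in case (i), and in that case
one is given by Proposition \ref{even}.

Let $b+c$ be odd and put $m:=2a+b+c$. If $m=1$, take the circle or the
manifold of Proposition \ref{block}. If $m\ge3$, apply Proposition \ref{odd}
to $a$ surfaces, $b$ copies of the hyperbolic block and $c$ circles.

If $a\ge1$, let the genus of $\Sigma_1$ tend to infinity. Then $b_1(Y)$ tends
to infinity, while $\pi_1(Y)$ has the fixed index $|G_m|$ in $\pi_1(Y/G_m)$.
So the minimal number of generators of $\pi_1(Y/G_m)$ is unbounded, and we
obtain infinitely many homotopy types. \QED

\medskip
{\it Proof of Theorem \ref{dim}.}
There is no symmetric space of non-compact type of dimension $1$, and Theorem
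\ref{restr} excludes $n\equiv2$ mod $4$. For the other dimensions apply
Theorem \ref{products} to $(\HH^2)^{n/2}$ if $4$ divides $n$, and to
$(\HH^2)^{(n-3)/2}\times\HH^3$ if $n$ is odd. \QED

\section{Further questions}

Each of our examples of dimension greater than $3$ has a connected double
covering, so none of them is an integral homology sphere.

\medskip
{\bf Question 1:} {\it Is there an integral homology sphere of dimension
greater than $3$ which is locally symmetric of non-compact type?}

\medskip
In even dimension Theorems \ref{products} and \ref{restr} leave open only the
products of real hyperbolic spaces with a factor of dimension at least $4$.

\medskip
{\bf Question 2:} {\it Does $\HH^{2m}$, for some $m\ge2$, occur as a factor
of the universal covering of a locally symmetric rational homology sphere?}

\medskip
{\bf Question 3:} {\it Are $d=2$ and $d=4$ the only values for which a
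rational homology sphere is the quotient of $(\HH^2)^d$ by an irreducible
lattice?}

\end{document}
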